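\documentclass{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cI}{\mathcal{I}}

\title{Transversal Hamilton decompositions of tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kelly's conjecture, proved for large orders by K\"uhn and Osthus, states that every regular tournament decomposes into Hamilton cycles. We prove a transversal version in the spirit of Rota's basis conjecture. Let $T_1,\dots,T_n$ be tournaments on the same $n$ vertices, where $n$ is large. We show that their arcs can be partitioned into Hamilton cycles, each taking exactly one arc from every $T_c$, if and only if at every vertex the sum of the $n$ out-degrees equals the sum of the $n$ in-degrees. In particular, this holds for any $n$ regular tournaments. In general, none of the tournaments needs to be regular, or even strongly connected.
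\end{abstract}

\section{Introduction}

Rota's basis conjecture~\cite{HR} asserts that the elements of any $n$ bases of an $n$-dimensional vector space can be regrouped into $n$ new bases, each containing one element of every old basis. It asks for a partition of all the available elements into transversals, which is much more than the existence of one transversal; see~\cite{MS} for asymptotic results. We study the corresponding problem for Hamilton cycles in tournaments. All paths and cycles in this paper are directed.

\begin{definition}
Let $\TT=(T_1,\dots,T_n)$ be a collection of tournaments on a set $V$ of $n$ vertices. We regard the arcs of $T_c$ as having color $c$, and arcs of different colors as different objects. A \emph{transversal Hamilton cycle} is a Hamilton cycle on $V$ formed by one arc of each color. A \emph{transversal Hamilton decomposition} of $\TT$ is a partition of all $n\binom n2$ colored arcs into transversal Hamilton cycles.
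\end{definition}

The existence of a single transversal Hamilton cycle has been studied extensively. Joos and Kim~\cite{JK} proved the transversal form of Dirac's theorem. Chakraborti, Kim, Lee, and Seo~\cite{CKLS} proved that for large $n$, a collection of $n$ tournaments has a transversal Hamilton cycle provided that at least $n-1$ of them are strongly connected. For packings, Anastos and Chakraborti~\cite{AC} found $\Omega(n^2)$ edge-disjoint transversal Hamilton cycles in any $n$ Dirac graphs.

For a single tournament, the decomposition problem is Kelly's conjecture: a tournament decomposes into Hamilton cycles as soon as the obvious degree condition holds, that is, as soon as it is regular. K\"uhn, Osthus, and Treglown~\cite{KOT2} proved this approximately, and K\"uhn and Osthus~\cite{KO} proved it exactly for all large tournaments. This suggests the following question.

\begin{question}\label{q}
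Which collections of $n$ tournaments on $n$ vertices have a transversal Hamilton decomposition? In particular, does every collection of regular tournaments have one?
\end{question}

A decomposition must consist of $\binom n2$ cycles, and each of them leaves each vertex once. Hence it can exist only if $\TT$ is \emph{balanced}, meaning that
\[
\sum_{c=1}^n d^+_{T_c}(v)=\sum_{c=1}^n d^-_{T_c}(v)=\binom n2\qquad\text{for every }v\in V.
\]
Our main result answers Question~\ref{q} for large $n$ by showing that there is no other obstruction. We are not aware of an earlier approximate version, even for regular tournaments.

\begin{theorem}\label{thm:main}
There is an $n_0$ such that for all $n\ge n_0$, a collection of $n$ tournaments on a common set of $n$ vertices has a transversal Hamilton decomposition if and only if it is balanced.
\end{theorem}

Some lower bound on $n$ is needed. Two copies of a directed triangle and one copy of its reverse form a balanced collection, and as noted in~\cite{CKLS}, this collection has no transversal Hamilton cycle.

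The members of a balanced collection can be far from Hamiltonian. For example, any $n/2$ transitive tournaments together with their reverses form a balanced collection. At the other extreme, we obtain the transversal version of Kelly's conjecture.

\begin{corollary}
Let $n\ge n_0$ be odd. Any $n$ regular tournaments on the same $n$ vertices have a transversal Hamilton decomposition. Any $n-1$ such tournaments decompose into Hamilton paths that each use one arc of every color.
\end{corollary}

The second statement follows from the first by adding one more regular tournament and then deleting its arc from every cycle.

\paragraph{Remarks on our proof strategy.}
Give each vertex its own color, and let it keep only out-arcs of that color. Every Hamilton cycle of the resulting digraph is transversal. Auxiliary digraphs of this kind appear in~\cite{JK}. We partition most of the colored arcs into $\Theta(n)$ such digraphs, each regular and expanding, and apply the decomposition theorem of~\cite{KO} to each as a black box.

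Two difficulties arise. First, such digraphs remove the out-arcs of a given color at a given vertex in batches of linear size, whereas the numbers $d^+_{T_c}(v)$ are arbitrary. We deal with the remainders by the absorption method~\cite{RRS}, which was applied to colors in~\cite{MMP}. Our absorber handles only the tail and the color of an arc, and leaves its head to be chosen later. Second, all in-degrees in all the digraphs must be made exactly equal. We arrange for the digraphs to overlap in a grid, and cancel the errors by random routing in the style of Valiant and Brebner~\cite{VB}.

\paragraph{Organization.}
Section~\ref{sec:prelim} contains notation, the results that we quote, and a proof sketch. Section~\ref{sec:patterns} constructs assignments of colors to vertices. Section~\ref{sec:balance} equalizes the in-degrees, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

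\subsection{Notation}

We write $a\ll b$ to mean that the positive constant $a$ is sufficiently small in terms of $b$, and we write $a=b\pm c$ for $|a-b|\le c$. Asymptotic notation refers to $n\to\infty$ with all constants fixed. From now on, $\TT$ is a balanced collection with vertex set $V$ and color set $C=[n]$, the number $n$ is large, and $m=\binom n2$.

\paragraph{Cells.}
A \emph{cell} is a pair $z=(v,c)\in V\times C$, and we put $N_0(z)=N^+_{T_c}(v)$. A colored arc is thus a cell $z$ together with a head $u\in N_0(z)$. Each vertex is the tail of $m$ colored arcs and the head of $m$ colored arcs, and each color has $m$ arcs.

A \emph{subcollection} $N$ is a choice of subsets $N(z)\subseteq N_0(z)$. It is \emph{$\eta$-full} if it omits at most $\eta n^2$ colored arcs with any given tail, at most $\eta n^2$ with any given head, and at most $\eta n^2$ of any given color. A cell is \emph{large} for $N$ if $|N(z)|\ge n/200$.

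\paragraph{Patterns.}
A \emph{matching} is a set of cells with distinct vertices and distinct colors. A \emph{pattern} is a matching of size $n$, which we also view as a bijection $\pi\colon V\to C$. Let $D_\pi(N)$ be the digraph on $V$ in which $v$ has out-neighborhood $N(v,\pi(v))$. Its Hamilton cycles are transversal Hamilton cycles of $\TT$.

\paragraph{Matrices.}
We identify sets of cells with $0$--$1$ matrices indexed by $V\times C$, and nonnegative integer matrices with bipartite multigraphs. The \emph{line sums} of a matrix are its row and column sums. For a function $\omega$ on cells and a matrix $B$, let $\omega(B)=\sum_z\omega(z)B(z)$.

\subsection{Robust outexpanders}

Unless called multidigraphs, our digraphs have no loops or parallel arcs, but they may have $2$-cycles. We write $\delta^0(D)$ for the smallest in- or out-degree of $D$. An $n$-vertex digraph is a \emph{robust $(\nu,\tau)$-outexpander} if for every vertex set $S$ with $\tau n\le |S|\le(1-\tau)n$, at least $|S|+\nu n$ vertices have at least $\nu n$ in-neighbors in $S$.

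\begin{theorem}[K\"uhn, Osthus, and Treglown~\cite{KOT}]\label{thm:KOT}
Let $1/n\ll\nu\le\tau\ll\alpha$. Every $n$-vertex robust $(\nu,\tau)$-outexpander $D$ with $\delta^0(D)\ge\alpha n$ has a Hamilton cycle.
\end{theorem}

\begin{theorem}[K\"uhn and Osthus~\cite{KO}]\label{thm:KO}
Let $1/n\ll\nu\le\tau\ll\alpha$. Every $d$-regular $n$-vertex robust $(\nu,\tau)$-outexpander with $d\ge\alpha n$ decomposes into Hamilton cycles.
\end{theorem}

\subsection{Rounding and concentration}

By K\H{o}nig's theorem, a bipartite multigraph of maximum degree at most $\Delta$ is a disjoint union of $\Delta$ matchings. By the integrality of flows, a nonnegative real matrix with integer line sums is a convex combination of integer matrices with the same line sums, each obtained by rounding every entry up or down. We call any such integer matrix a \emph{rounding}.

We use the Chernoff bound in the following form. If $X$ is a sum of independent random variables with values in $[0,a]$, and $\mathbb EX\le\mu$, then for $0<t\le\mu$,
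\[
\mathbb P(|X-\mathbb EX|\ge t)\le 2\exp\big(-t^2/(3a\mu)\big).
\]
In every application the right side is $\exp(-n^{\Omega(1)})$, and we take a union bound over polynomially many events.

\subsection{Proof sketch}

\noindent\textbf{Step 1: Empty the small cells.}
We remove a few transversal Hamilton cycles so that every cell becomes empty or has linear size.

\smallskip\noindent\textbf{Step 2: Set up an absorber.}
We reserve some patterns $\rho_j$ whose digraphs are robustly Hamiltonian, together with a star forest for each. At this point we record only how often each cell will be used.

\smallskip\noindent\textbf{Step 3: Choose the main patterns.}
We find $\Theta(n)$ pseudorandom patterns such that using each of them $d=\Theta(n)$ times almost exhausts every cell.

\smallskip\noindent\textbf{Step 4: Absorb the remainder.}
With the help of the stars, we split the remaining uses of cells into patterns that are each close to some $\rho_j$. We realize these patterns by Hamilton cycles.

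\smallskip\noindent\textbf{Step 5: Decompose the rest.}
Every cell now holds exactly $d$ arcs for each main pattern through it. We share out these arcs so that every main pattern receives a $d$-regular robust outexpander, and apply Theorem~\ref{thm:KO}.

\section{Patterns}\label{sec:patterns}

\subsection{Balanced collections}

Call two distinct vertices \emph{friends} if they lie together in $N_0(z)$ for at least $n^2/1000$ cells $z$.

\begin{lemma}\label{lem:facts}
Let $1/n\ll\eta\ll\kappa\ll1$, and let $N$ be $\eta$-full.
\begin{enumerate}[(a)]
\item For $t\ge0$, each color has at most $2t+1$ cells with $|N_0(z)|\le t$. For $x\ge\sqrt\eta$, at most $6xn^2$ cells have $|N(z)|<xn$.
\item Each vertex is in at least $0.46n$ large cells, and each color is in at least $0.95n$ large cells.
\item Each vertex is a friend of all but at most $n/50$ vertices.
\item Any two friends lie together in at least $\kappa n^2$ sets $N(z)$ of size at least $\kappa n$.
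\end{enumerate}
\end{lemma}

\begin{proof}
(a) Among any $k$ vertices of a tournament, one has out-degree at least $(k-1)/2$. This gives the first statement, which is standard (see, e.g.,~\cite{CKLS}). Hence at most $n(4xn+1)$ cells have $|N_0(z)|\le2xn$. Also, at most $\eta n^2/x$ cells lose $xn$ or more arcs in $N$.

(b) Consider the cells with $|N_0(z)|\ge n/100$. Each color is in at least $0.98n-1$ of them by (a). Each vertex is in at least $0.48n$ of them, since its out-degrees sum to $m$. At any vertex or color, at most $200\eta n$ of these cells fail to be large.

(c) Let $S_u=\{z:u\in N_0(z)\}$. It has size $m$, and its complement has size $m+n$. Fix $u$, let $U$ be the set of other vertices that are not friends of $u$, and let $k=|U|$. For $u'\in U$, the set $S_{u'}$ differs from the complement of $S_u$ in at most $n^2/500+n$ cells. So $|S_{u'}\triangle S_{u''}|\le n^2/200$ for all $u',u''\in U$. On the other hand, in each color, every triple in $U$ contains a vertex that beats exactly one of the other two. Thus
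\[
n\binom k3\le\sum_{\{u',u''\}\subseteq U}|S_{u'}\triangle S_{u''}|\le\frac{n^2}{200}\binom k2,
\]
which gives $k\le 3n/200+2$.

(d) By (a), there are at least $(10^{-3}-2\eta-6\kappa)n^2\ge\kappa n^2$ such cells.
\end{proof}

We enlarge matchings by the following operation. Suppose that a matching $\mu$ misses a vertex $v$ and a color $c$. A \emph{switch} replaces a cell $(v',c')\in\mu$, called the \emph{helper}, by the two cells $(v,c')$ and $(v',c)$.

\begin{lemma}\label{lem:switch}
Let $\mathcal U$ be a set of cells containing at least $0.4n$ cells at each vertex and at least $0.9n$ cells of each color. If a matching of size at least $0.9n$ misses $v$ and $c$, then there are at least $0.2n$ helpers for which both new cells lie in $\mathcal U$.
\end{lemma}

\begin{proof}
At least $0.3n$ cells $(v',c')$ of the matching have $(v,c')\in\mathcal U$. At most $0.1n$ of them have $(v',c)\notin\mathcal U$.
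\end{proof}

The next lemma derives expansion from common in-neighbors of friends.

\begin{lemma}\label{lem:expand}
Let $1/n\ll\nu\ll\tau,\alpha,\chi\le1$, and put $\xi=\alpha\chi/20$. Let $D$ be a digraph on $V$ with $\delta^0(D)\ge\alpha n$. Let $p$ be a $V\times V$ matrix supported on the arcs of $D$, with entries in $[0,1/(\alpha n)]$, row sums at most $1$, column sums at most $1+\xi$, and total sum at least $(1-\xi)n$. Suppose that $\sum_v p(v,u)p(v,u')\ge\chi/n$ for all friends $u,u'$. Then $D$ is a robust $(\nu,\tau)$-outexpander.
\end{lemma}

\begin{proof}
Let $\tau n\le|S|\le(1-\tau)n$, let $R$ be the set of vertices with at least $\nu n$ in-neighbors in $S$, and suppose that $|R|<|S|+\nu n$. Counting arcs with tail in $S$ gives $|R|\ge\alpha n-\nu n/\tau\ge\alpha n/3$. Since $R\ne V$, the in-degree condition gives $|S|\le(1-\alpha+\nu)n$, so $|V\setminus R|\ge\alpha n/3$. By Lemma~\ref{lem:facts}(c), there are at least $\alpha n^2/9$ pairs of friends between $R$ and $V\setminus R$. Writing $p(\cdot,\cdot)$ also for sums over sets, we obtain
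\[
\frac{\alpha\chi n}9\le\sum_v p(v,R)\,p(v,V\setminus R)\le p(S,V\setminus R)+p(V\setminus S,R).
\]
We have $p(S,V\setminus R)\le\nu n/\alpha$, and so $p(S,R)\ge|S|-\xi n-\nu n/\alpha$. Hence
\[
p(V\setminus S,R)\le(1+\xi)|R|-p(S,R)\le2\xi n+2\nu n/\alpha.
\]
Together these give $\alpha\chi/9\le\alpha\chi/10+3\nu/\alpha$, a contradiction.
\end{proof}

\subsection{Pseudorandom matchings}

We next cut almost all of a regular bipartite multigraph into small matchings, each of which samples a given family of functions accurately.

\begin{lemma}\label{lem:pieces}
Let $1/n\ll1/H\le1$. Let $q$ be an integer with $n\le q^4\le Hn$, and put $s=q^2$ and $k=n/s$. Let $B$ be a $V\times C$ matrix with integer entries in $[0,H]$ and all line sums equal to $s^2$. Let $\Omega$ be a family of at most $n^3$ functions from cells to $[0,1]$. Then there are partitions $(V_i)_{i\in\mathbb Z_s}$ of $V$ and $(C_j)_{j\in\mathbb Z_s}$ of $C$, and matchings $P(i,j,t)\subseteq V_i\times C_j$ for $i,j,t\in\mathbb Z_s$, called \emph{pieces}, such that:
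\begin{enumerate}[(a)]
\item each cell $z$ lies in at least $B(z)-30$ and at most $B(z)$ pieces;
\item each vertex and each color is covered by $(1-o(1))s^2$ pieces;
\item $\omega(P)=\omega(B)/s^3\pm q^{-1/4}k$ for every piece $P$ and every $\omega\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each color, and then each vertex, an independent uniform label in $\mathbb Z_s\times\mathbb Z_q$. The first coordinates define the two partitions. A \emph{block} is the part of $B$ between the vertices with one label and the colors with one label. For $i,j\in\mathbb Z_s$ and $h\in\mathbb Z_q$, let $B_{ijh}$ be the union of the $q$ disjoint blocks with labels $(i,x)$ and $(j,x+h)$, where $x\in\mathbb Z_q$.

Note that $k\ge q^2/H$. By the Chernoff bound, with high probability each label is given to at most $2k/q$ vertices, and every vertex or color sends $q\pm q^{2/3}$ edges of $B$ to each label class on the other side. Moreover, the $\omega$-weight of $B$ on $V\times C_j$ is $\omega(B)/s\pm q^{-1/3}s^2k$ for all $j$ and all $\omega\in\Omega$. Given such color labels, $\omega(B_{ijh})$ is a sum of independent contributions of the vertices, each at most $2q$, and its mean is $q^{-3}$ times the preceding weight. So we can fix labels that also satisfy
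\[
\omega(B_{ijh})=\omega(B)/q^5\pm2q^{2/3}k\qquad\text{for all }i,j,h\text{ and }\omega\in\Omega.
\]

Split each block into $q'=\lfloor q+q^{2/3}\rfloor$ matchings. Number them $1,\dots,q'$ uniformly at random, independently for different blocks. Identify $\mathbb Z_s$ with $\mathbb Z_q\times[q]$ by any bijection. For $t=(h,y)$, let $P(i,j,t)$ be the union of the matchings numbered $y$ in the blocks of $B_{ijh}$.

Each vertex or color keeps at least $q-2q^{2/3}$ edges in each of its $q^3$ blocks, which gives (b). The copies of a cell lie in different matchings, so the probability that $30$ of them receive numbers above $q$ is at most $H^{30}q^{-10}=o(n^{-2})$. This gives (a) with high probability. Finally, $\omega(P(i,j,t))$ is a sum of $q$ independent terms in $[0,2k/q]$. Since $\omega(B)/s^3\le k$, its mean is
\[
\omega(B_{ijh})/q'=\omega(B)/s^3\pm4q^{-1/3}k.
\]
With high probability it is within $q^{-1/3}k$ of its mean, which gives (c).
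\end{proof}

\subsection{Flexible patterns}

\begin{definition}
A pattern $\rho$ is \emph{$\zeta$-flexible} for $N$ if the following holds. For every digraph $R$ on $V$ with all in- and out-degrees at most $\zeta n$, and every union $Q$ of vertex-disjoint paths on $V$ with at most $\zeta n$ arcs in total, the digraph $(D_\rho(N)-R)\cup Q$ has a Hamilton cycle containing $Q$.
\end{definition}

Here the arcs of $Q$ need not belong to $D_\rho(N)$.

\begin{lemma}\label{lem:flex}
Let $1/n\ll\eta\ll\zeta\ll\beta\ll1$. Every $\eta$-full subcollection $N$ has a $\zeta$-flexible pattern $\rho$ with $|N(z)|\ge\beta n$ for all $z\in\rho$.
\end{lemma}

\begin{proof}
Choose constants with $\zeta\ll\nu\ll\tau\ll\beta\ll\kappa\ll1$. Put $p(z,u)=1/|N_0(z)|$ if $u\in N(z)$ and $|N(z)|\ge\beta n$, and put $p(z,u)=0$ otherwise. Let $\Omega$ consist of the functions $\beta n\,p(\cdot,u)$ for $u\in V$, the function $\sum_u p(\cdot,u)$, and, for each pair of friends, the indicator of the cells counted in Lemma~\ref{lem:facts}(d).

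Take $q$ with $n/\eta\le q^4\le2n/\eta$, and let $B$ be a rounding of the matrix $q^4|N_0(z)|/m$. Apply Lemma~\ref{lem:pieces}, and let $\mu=\bigcup_iP(i,i,0)$. This is a matching, and
\[
\omega(\mu)=\frac1m\sum_z\omega(z)|N_0(z)|\pm2\eta n\qquad\text{for all }\omega\in\Omega.
\]
In particular, $\sum_{z\in\mu}p(z,u)\le1+2\eta/\beta$ for every $u$. By Lemma~\ref{lem:facts}(a), at most $6\beta^2n^3$ arcs of $N$ lie in cells with $|N(z)|<\beta n$. Hence
\[
\sum_{z\in\mu}\sum_up(z,u)\ge(1-13\beta^2)n.
\]
Also, any two friends lie together in $N(z)$ for at least $1.5\kappa^2n$ cells $z\in\mu$ with $|N(z)|\ge\kappa n$.

Delete from $\mu$ the cells with $|N(z)|<\beta n$. At least $(1-13\beta^2)n$ cells remain. By Lemmas~\ref{lem:facts}(b) and~\ref{lem:switch}, at most $13\beta^2n$ switches that introduce only large cells turn this matching into a pattern $\rho$. Then $\delta^0(D_\rho(N))\ge\beta n$, where the bound on in-degrees holds because any two friends still have $\kappa^2n$ common in-neighbors.

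Form the matrix whose row $v$ is $p((v,\rho(v)),\cdot)$ if $(v,\rho(v))\in\mu$, and is zero otherwise. Its total sum is at least $(1-26\beta^2)n$, and it satisfies the hypotheses of Lemma~\ref{lem:expand} with $\alpha=\beta$ and $\chi=\kappa^2$. So $D_\rho(N)$ is a robust $(\nu,\tau)$-outexpander.

Given $R$ and $Q$, delete the arcs of $R$. Contract each path of $Q$ to a vertex that inherits the in-arcs of its first vertex and the out-arcs of its last vertex, and discard loops. The deletion removes at most $\zeta n$ in-arcs and $\zeta n$ out-arcs at each vertex, and the contraction involves at most $2\zeta n$ vertices. The result is therefore a robust $(\nu/2,2\tau)$-outexpander with all in- and out-degrees at least $\beta n/2$. It has a Hamilton cycle by Theorem~\ref{thm:KOT}, and undoing the contractions finishes the proof.
\end{proof}

\section{Equalizing the in-degrees}\label{sec:balance}

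Let $s$ be odd, and let $P(i,j,t)\subseteq V_i\times C_j$ be pieces indexed as in Lemma~\ref{lem:pieces}. Let $\cI$ be the set of the $3s^2$ symbols $X(a,t)$, $Y(a,t)$, $Z(a,t)$ with $a,t\in\mathbb Z_s$. Define matchings
\begin{equation}\label{eq:mu}
\begin{gathered}
\mu_{X(a,t)}=\bigcup_iP(i,i+a,t),\qquad
\mu_{Y(a,t)}=\bigcup_iP(i,a-i,t),\\
\mu_{Z(a,t)}=\bigcup_iP(i,i+a,t+i).
\end{gathered}
\end{equation}
Each piece occurs for exactly three indices, one of each type, which we call its \emph{owners}. The indices $X(a,t)$ and $Y(a',t)$ own exactly one piece in common, and this is a bijection between triples $(a,a',t)$ and pieces. The same holds for $X(a,t)$ and $Z(a,t')$ and the triples $(a,t,t')$.

Now suppose that we also have a pattern $\pi_x$ for each $x\in\cI$. Let $b(z)$ be the number of indices $x$ with $z\in\pi_x$. A cell of a piece is \emph{shared} if it lies in $\pi_x$ for all three owners $x$ of that piece.

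\begin{lemma}\label{lem:balance}
Let $1/n\ll\theta\ll\eta\ll\kappa\ll1$, let $n\le s^2\le2n/\theta$, and let $d\ge\theta n/13$ be an integer. Suppose that a subcollection $N$ satisfies the following.
\begin{enumerate}[label=\textbf{A\arabic*}]
\item\label{A1} $|N(z)|=d\,b(z)$ for all $z$, and every vertex lies in exactly $3s^2d$ of the sets $N(z)$.
\item\label{A2} $\sum_{z\in\pi_x:\,u\in N(z)}1/b(z)=(1\pm3\eta)d$ for all $x\in\cI$ and $u\in V$.
\item\label{A3} For any two friends $u,u'$, every piece has at least $\kappa^2n/s$ shared cells $z$ with $u,u'\in N(z)$.
\end{enumerate}
Then the colored arcs of $N$ can be partitioned into transversal Hamilton cycles.
\end{lemma}

\begin{proof}
We will partition each $N(z)$ into $d$-sets $N_x(z)$, one for each $x$ with $z\in\pi_x$. Let $D_x$ be the digraph in which $v$ has out-neighborhood $N_x(v,\pi_x(v))$. All out-degrees of $D_x$ equal $d$, and our task is to control the in-degrees. We first describe how errors are broken up and moved.

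\begin{claim}\label{cl:pairs}
Let $\Delta\ge1$, and let $g\in[-\Delta,\Delta]^V$ have sum zero. Then $g=\sum w(u,u')(\one_u-\one_{u'})$ for some nonnegative weights $w$ on ordered pairs of friends, such that the pairs containing any given vertex have total weight at most $5\Delta$. If $g$ is integral, then $w$ can be chosen integral.
\end{claim}

\begin{proof}
Transport the positive part of $g$ to its negative part. This gives weights on arbitrary pairs, with total at most $n\Delta/2$ and with at most $\Delta$ at each vertex. Any two vertices have at least $0.9n$ common friends. Replace each pair $(u,u')$ by the pairs $(u,u'')$ and $(u'',u')$, where $u''$ is a common friend. In the real case, spread its weight evenly over the choices of $u''$. In the integral case, send each unit through a least used choice. Either way, each vertex serves as $u''$ with total weight at most $2\Delta$.
\end{proof}

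The \emph{route} from $X(a,t)$ is the random walk
\[
X(a,t),\quad Y(a',t),\quad X(a^*,t),\quad Z(a^*,t'),\quad X(a^*,t^*).
\]
The route from $Y(a,t)$ first moves to $X(a'',t)$, the route from $Z(a,t)$ first moves to $X(a,t'')$, and both then continue as above. All new coordinates are independent and uniform in $\mathbb Z_s$. Each step \emph{crosses} the piece that its two ends own in common.

The end of a route is uniform among the indices of type $X$, whatever its start. If the start is uniform among the $s^2$ indices of one type, then each step crosses a uniformly random one of the $s^3$ pieces. There are three types and at most five steps, so for every piece $P$,
\begin{equation}\label{eq:load}
\sum_{x\in\cI}\mathbb E[\text{number of crossings of $P$ by the route from $x$}]\le15/s.
\end{equation}

\paragraph{Step 1. A fractional solution.}
For $z\in\pi_x$ and $u\in N(z)$, start with $p(z,x,u)=1/b(z)$. Then
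\begin{equation}\label{eq:marg}
\sum_xp(z,x,u)=1\qquad\text{and}\qquad\sum_up(z,x,u)=d.
\end{equation}
Let $g_x(u)=\sum_zp(z,x,u)-d$. By \ref{A1} and \ref{A2}, each $g_x$ has sum zero, $\sum_xg_x=0$, and $|g_x(u)|\le3\eta d$. Let $w_x$ be the weights given by Claim~\ref{cl:pairs} for $g_x$.

Let $x,x'$ be two owners of a piece. To \emph{transfer} an amount $w$ of a pair of friends $(u,u')$ from $x$ to $x'$, divide $w$ evenly among the shared cells $z$ of that piece with $u,u'\in N(z)$. At each such cell, subtract its share from $p(z,x,u)$ and $p(z,x',u')$, and add it to $p(z,x,u')$ and $p(z,x',u)$. This preserves \eqref{eq:marg} and moves $w(\one_u-\one_{u'})$ from $g_x$ to $g_{x'}$.

For every $x$, every pair $(u,u')$, and every possible route from $x$, transfer $w_x(u,u')$ times the probability of the route along each of its steps. Each index loses its own error, and each index of type $X$ gains $s^{-2}\sum_xg_x=0$. So now $\sum_zp(z,x,u)=d$ for all $x$ and $u$.

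The pieces owned by $x$ are disjoint, so a value $p(z,x,u)$ is affected by crossings of at most one piece. By \eqref{eq:load} and \ref{A3}, it has changed by at most
\[
\frac{15}{s}\cdot15\eta d\cdot\frac{s}{\kappa^2n}\le\frac d{2n}\le\frac1{2b(z)}.
\]

\paragraph{Step 2. Random rounding.}
For each cell $z$ with $b(z)>0$, the numbers $2p(z,x,u)-1/b(z)$ are nonnegative and satisfy \eqref{eq:marg}. They are therefore the marginals of some random partition of $N(z)$ into $d$-sets $N_x(z)$. Independently for each cell, use this random partition with probability $1/2$, and a uniformly random partition into $d$-sets otherwise.

Then $\mathbb P(u\in N_x(z))=p(z,x,u)$. Moreover, for distinct $u,u'\in N(z)$ and any $x,x'$ with $z\in\pi_x\cap\pi_{x'}$, possibly equal,
\[
\mathbb P\big(u\in N_x(z),\ u'\in N_{x'}(z)\big)\ge\frac{d(d-1)}{2n^2}\ge\frac{\theta^2}{400}.
\]
Since $n/s\ge\sqrt{\theta n/2}$, the Chernoff bound gives an outcome with the following properties.
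\begin{enumerate}[label=\textbf{B\arabic*}]
\item\label{B1} All in-degrees in all the $D_x$ are $d\pm n^{0.55}$.
\item\label{B2} For any two friends $u,u'$, any piece $P$, and any owners $x,x'$ of $P$, possibly equal, at least $\kappa^2\theta^2n/(800s)$ shared cells $z$ of $P$ have $u\in N_x(z)$ and $u'\in N_{x'}(z)$.
\end{enumerate}

\paragraph{Step 3. Exact correction.}
Now let $g_x(u)=d^-_{D_x}(u)-d$. Again each $g_x$ has sum zero and $\sum_xg_x=0$. By \ref{B1}, we can apply the integral case of Claim~\ref{cl:pairs} with $\Delta=n^{0.55}$. This gives a multiset of ordered pairs of friends for each $x$. As $\sum_xg_x=0$, all these pairs together form a multidigraph on $V$ in which every vertex has equal in- and out-degree. Decompose it into cycles.

Independently for each cycle, choose a uniform end $X(a^*,t^*)$. For each pair on that cycle, choose a route from its own index, conditioned on having this end. Each route has the distribution described earlier. Fix a piece $P$ and a vertex $u$. By \eqref{eq:load}, the expected number of crossings of $P$ by pairs containing $u$ is at most $75n^{0.55}/s\le75n^{0.05}$. Each cycle contributes at most $10$ such crossings. So we can choose the routes such that this number is at most $n^{0.1}$ for all $P$ and $u$.

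Whenever a pair $(u,u')$ steps from $x$ to $x'$ across $P$, choose a cell $z$ as in \ref{B2} in which neither $u$ nor $u'$ has been moved yet. Exchange $u$ and $u'$ between $N_x(z)$ and $N_{x'}(z)$. Such a cell exists, because \ref{B2} offers $\Omega(\sqrt n)$ cells and at most $2n^{0.1}$ are excluded.

The exchanges along a route move $\one_u-\one_{u'}$ from the in-degree vector at its start to the one at its end. The contributions of a cycle cancel at their common end. Hence every $D_x$ is now $d$-regular.

Summing \ref{B2} with $x=x'$ over the $s$ pieces owned by $x$ shows that any two friends still have at least $\chi n$ common in-neighbors in $D_x$, where $\chi=\kappa^2\theta^2/2000$. Take $1/n\ll\nu\ll\tau\ll\theta$, and apply Lemma~\ref{lem:expand} with $\alpha=\theta/13$ to the adjacency matrix of $D_x$ divided by $d$. It shows that $D_x$ is a robust $(\nu,\tau)$-outexpander. By Theorem~\ref{thm:KO}, each $D_x$ decomposes into Hamilton cycles. These are transversal because $\pi_x$ is a pattern.
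\end{proof}

\section{Transversal Hamilton decompositions}\label{sec:proof}

Our absorber rests on the following lemma. A \emph{cycle system} is a union of vertex-disjoint cycles, where loops and $2$-cycles are allowed.

\begin{lemma}\label{lem:stars}
Let $1/n\ll\gamma\ll1$ and $r=\lceil11/\gamma\rceil$. Let $F$ be a spanning forest on $V$ consisting of at most $\gamma n$ stars, each with at most $r$ leaves. Let $G$ be an $e$-regular multidigraph on $V$, possibly with loops. Add to $G$ exactly $e$ copies of both orientations of each edge of $F$. Then the resulting multidigraph decomposes into at most $50e/\gamma^2$ cycle systems, each covering at most $3\gamma n$ vertices.
\end{lemma}

\begin{proof}
Contract each star to a point, keeping all arcs of $G$. Add dummy loops to make the result $(r+1)e$-regular, apply K\H{o}nig's theorem, and discard the dummy loops. This partitions $G$ into $(r+1)e$ classes. In each class, each star contains either no end of an arc, or exactly one head and exactly one tail.

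In the latter case, add to the class the path in the star from that head to that tail. Each class becomes a cycle system with at most three vertices in every star. An arc from a leaf to its center is used at most $e$ times, since the leaf is the head of $e$ arcs of $G$. Similarly, the reverse arc is used at most $e$ times.

The unused arcs have equal in- and out-degree at every leaf, so they pair up into $2$-cycles. View these as the edges of a bipartite multigraph of maximum degree at most $re$. Split it into $re$ matchings, and split each matching into at most $\lceil1/\gamma\rceil$ parts with at most $\gamma n$ edges. In total we have at most $(r+1)e+re\lceil1/\gamma\rceil\le50e/\gamma^2$ cycle systems.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have seen that balance is necessary. Let $\TT$ be balanced, and choose constants with
\[
1/n\ll\theta\ll\varepsilon\ll\gamma\ll\lambda\ll\eta\ll\zeta\ll\beta\ll\kappa\ll1.
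\]

\paragraph{Step 1. Empty the small cells.}
Call a cell \emph{small} if $|N_0(z)|<\lambda n$. By Lemma~\ref{lem:facts}(a), each color has at most $3\lambda n$ small cells. So the small cells contain at most $3\lambda^2n^3$ colored arcs, and each of these shares a vertex or a color with at most $11\lambda n^2$ others. Greedily partition these arcs into at most $\eta n^2/10$ sets $Q$, each consisting of at most $\zeta n/10$ vertex-disjoint arcs of distinct colors.

We extend the sets $Q$, one at a time, to transversal Hamilton cycles, which we remove. The current subcollection $N$ is always $\eta$-full, so Lemma~\ref{lem:flex} gives a $\zeta$-flexible pattern $\rho$ for it. Insert the cells of $Q$ into $\rho$, and delete the at most $2|Q|$ cells that conflict with them. By Lemma~\ref{lem:switch}, at most $|Q|$ switches complete this matching to a pattern $\rho'$, where we introduce only large cells and never take a cell of $Q$ as the helper.

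Apart from the cells of $Q$, there are at most $2|Q|$ cells $z\in\rho'\setminus\rho$, and they are large. Choose for each of them a head in $N(z)$. We take these heads to be distinct, and to avoid both the vertices of $Q$ and the vertices of these cells. Together with $Q$, the chosen arcs form vertex-disjoint paths. Flexibility extends them to a Hamilton cycle that uses each cell of $\rho'$ once.

Outside $Q$, this cycle uses only cells with $|N(z)|\ge\beta n$. Hence the process ends with a subcollection $N_1$ in which every cell is empty or has size at least $\lambda n$. Put $A(z)=|N_1(z)|$. All line sums of $A$ equal some $m_1\ge m-\eta n^2/10$, and every vertex lies in exactly $m_1$ of the sets $N_1(z)$. From now on, ``large'' and ``empty'' refer to $N_1$.

\paragraph{Step 2. Set up an absorber.}
Mark each colored arc of $N_1$ independently with probability $\eta/10$. Fix an outcome in which every nonempty cell has at least $\eta\lambda n/20$ marked arcs and the unmarked arcs form an $\eta/2$-full subcollection $N'$.

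Let $e=\lfloor\varepsilon n\rfloor$. Apply Lemma~\ref{lem:flex} $e$ times, starting from $N'$ and each time emptying the cells of the pattern just found. This removes at most $\varepsilon n^2$ arcs with any given tail, head, or color, so the subcollection remains $\eta$-full. We obtain disjoint patterns $\rho_1,\dots,\rho_e$, each $\zeta$-flexible for $N'$. Let $N^*$ be the $\eta$-full subcollection that remains at the end.

For $j=1,\dots,e$ in turn, we choose a star forest $F_j$ as in Lemma~\ref{lem:stars}. The two \emph{star cells} of an edge $vw$ of $F_j$ are $(v,\rho_j(w))$ and $(w,\rho_j(v))$. We require all star cells to be large and distinct. The earlier forests use at most $re\le n/1000$ star cells at any vertex or color. So by Lemma~\ref{lem:facts}(b), each $v$ has at least $0.4n$ admissible neighbors $w$. A random choice gives a set of at most $\gamma n$ centers that contains at least $\gamma n/10$ admissible neighbors of every vertex. Join the other vertices greedily to admissible centers with fewer than $r$ leaves. This is possible because $n/r<\gamma n/10$.

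Choose an odd $q$ with $n/\theta\le q^4\le2n/\theta$, and put
\[
s=q^2,\qquad M=3s^2,\qquad d=\left\lfloor\frac{m_1-e\lceil\sqrt\varepsilon n\rceil}{M}\right\rfloor .
\]
Then $\theta n/13\le d\le\theta n/6$. Since $M/e=O(1)$, we can write $m_1-Md=f_1+\dots+f_e$ with integers $f_j\in[\sqrt\varepsilon n,2\sqrt\varepsilon n]$.

Let $K_j$ be the matrix with entry $e$ at each star cell of $F_j$, entry $f_j-e-e\deg_{F_j}(v)$ at $(v,\rho_j(v))$ for each $v$, and zeros elsewhere. It is nonnegative, and its line sums are $f_j-e$. The matrix $K=\sum_jK_j$ is supported on nonempty cells, and its entries are at most $3\sqrt\varepsilon n$. Thus $A'=A-K$ is nonnegative, and all its line sums equal $L=Md+e^2$.

\paragraph{Step 3. Choose the main patterns.}
Let $B$ be a rounding of $s^2A'/L$. Its line sums are $s^2$ and its entries are at most $7/\theta$. Since every nonzero entry of $A$ is at least $\lambda n$, we have
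\begin{equation}\label{eq:B}
B(z)/s^2=(1\pm\gamma)A(z)/m_1\qquad\text{for all }z.
\end{equation}
Let $\Omega$ consist of the constant function $1$ and the functions
\[
\frac{\lambda n}{A(z)}\one[u\in N_1(z)],\qquad
\frac{\lambda n}{A(z)}\one[u\in N^*(z)],\qquad
\one[u,u'\in N^*(z)],
\]
for all vertices $u$ and all pairs of friends $u,u'$. The displayed functions are taken to be zero on empty cells. Apply Lemma~\ref{lem:pieces}, and define $\mu_x$ for $x\in\cI$ by \eqref{eq:mu}. Each $\mu_x$ misses at most $q^{-1/4}n$ vertices. Each vertex or color is missed by $o(n)$ of the $M$ matchings.

\begin{claim}\label{cl:complete}
There are patterns $\pi_x$ for $x\in\cI$ such that $\pi_x$ differs from $\mu_x$ in $o(n)$ cells, all but at most $4\gamma n/s$ cells of each piece are shared, $b(z)=3B(z)\pm130$ for all $z$, and $b(z)=0$ for empty $z$.
\end{claim}

\begin{proof}
Complete the matchings one after another by switches. In each switch, we require the following.
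\begin{itemize}
\item The two new cells are large and were not introduced by any earlier switch.
\item The vertex and the color of the helper have each occurred in fewer than $n/100$ earlier helpers.
\item The helper belongs to a piece owned by the current index $x$, and this piece has so far supplied fewer than $\gamma n/s$ helpers for $x$.
\end{itemize}
Under these rules, at most $n/100+o(n)$ cells are ever introduced at any vertex or color. So Lemma~\ref{lem:switch} gives $0.2n$ helpers that obey the first rule. There are $o(n)$ switches for each index and $o(n^2)$ in total, so the other two rules exclude $o(n)$ helpers. Choose the helper uniformly among those remaining, of which there are at least $n/10$.

A cell $z$ lies in at most $21/\theta$ of the $\mu_x$. Conditioned on the past, it serves as a helper for a given $x$ with probability at most $10q^{-1/4}$. So it serves as a helper for $40$ different indices with probability $O(q^{-10})=o(n^{-2})$. Fix an outcome in which no cell does so. Then Lemma~\ref{lem:pieces}(a) gives $3B(z)-130\le b(z)\le3B(z)+1$. The other assertions follow from the rules.
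\end{proof}

\paragraph{Step 4. Absorb the remainder.}
Put $E(z)=A'(z)-d\,b(z)$. All line sums of $E$ equal $e^2$, and $E$ vanishes on empty cells. On nonempty cells, Claim~\ref{cl:complete} gives
\[
E(z)=\frac{e^2}{L}A'(z)\pm133d .
\]
Here $\lambda n/2\le A'(z)\le n$, $\ n^2/3\le L\le n^2/2$, and $d\le\theta n$. Therefore $0\le E(z)\le\varepsilon n$. By K\H{o}nig's theorem, $E=E_1+\dots+E_e$ for nonnegative integer matrices $E_j$ with all line sums equal to $e$.

Fix $j$, and identify the cell $(v,\rho_j(w))$ with an auxiliary arc from $v$ to $w$. Then $E_j$ is an $e$-regular multidigraph, the star cells are the two orientations of the edges of $F_j$, and the cells of $\rho_j$ are the loops. Apply Lemma~\ref{lem:stars}. Since $50e/\gamma^2\le f_j$, we can add empty systems to get exactly $f_j$ cycle systems. Turn each into a pattern $\sigma$ by adding a loop at every vertex that it misses. Then $|\sigma\setminus\rho_j|\le3\gamma n$. Exactly $f_j-e-e\deg_{F_j}(v)$ loops are added at $v$, so these $f_j$ patterns sum to $E_j+K_j$.

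We realize all these patterns, for all $j$, by arc-disjoint Hamilton cycles in $N_1$. Let $\sigma$ be the next pattern, and suppose that it came from $\rho_j$. For each $z\in\sigma\setminus\rho_j$, choose an unused marked arc in $z$, such that the chosen arcs are vertex-disjoint. This is possible because $z$ is used $E(z)+K(z)\le4\sqrt\varepsilon n$ times in the whole step, at most $6\gamma n$ heads are forbidden, and $z$ has at least $\eta\lambda n/20$ marked arcs.

Since $\rho_1,\dots,\rho_e$ are disjoint, the arcs of $D_{\rho_j}(N')$ have so far been used only by cycles with the same $j$. There are at most $f_j\le\zeta n$ of those. Flexibility therefore extends the chosen arcs, by unused arcs of $D_{\rho_j}(N')$, to a Hamilton cycle. It uses each cell of $\sigma$ once, so it is transversal.

Let $N_2$ be the subcollection left after all these cycles are removed. We used only marked arcs and arcs in cells of the $\rho_j$, so
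\begin{equation}\label{eq:sandwich}
N^*(z)\subseteq N_2(z)\subseteq N_1(z)\qquad\text{and}\qquad |N_2(z)|\ge(1-\gamma)A(z).
\end{equation}

\paragraph{Step 5. Decompose the rest.}
We check that Lemma~\ref{lem:balance} applies to $N_2$. We have $|N_2(z)|=A(z)-K(z)-E(z)=d\,b(z)$. Step~4 removed $m_1-Md$ Hamilton cycles, so every vertex is the head of exactly $Md$ remaining arcs. This is \ref{A1}.

Fix $x$ and $u$. By Lemma~\ref{lem:pieces}(c), \eqref{eq:B}, and Claim~\ref{cl:complete},
\[
\sum_{z\in\pi_x:\,u\in N_1(z)}\frac1{A(z)}\le1+2\gamma
\]
and
\[
\sum_{z\in\pi_x:\,u\in N^*(z)}\frac1{A(z)}\ge(1-\gamma)\frac{m-\eta n^2}{m_1}-o(1)\ge1-3\eta .
\]
As $1/b(z)=d/|N_2(z)|$, these bounds and \eqref{eq:sandwich} give \ref{A2}.

Finally, let $u,u'$ be friends. By Lemma~\ref{lem:facts}(d) applied to $N^*$, the cells with $u,u'\in N^*(z)$ have total $A$-weight at least $\kappa^2n^3$. By Lemma~\ref{lem:pieces}(c) and \eqref{eq:B}, each piece contains at least
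\[
\frac{(1-\gamma)\kappa^2n^3}{m_1s}-o(n/s)\ge\frac{1.9\kappa^2n}{s}
\]
of these cells. At most $4\gamma n/s$ of them are not shared, which gives \ref{A3}.

Lemma~\ref{lem:balance} now partitions $N_2$ into transversal Hamilton cycles. Together with the cycles removed in Steps 1 and 4, they form a transversal Hamilton decomposition of $\TT$.
\end{proof}

\section{Concluding remarks}

There is an analogous problem for paths. If $n-1$ tournaments on $n$ vertices decompose into Hamilton paths with one arc of each color, then every vertex has total out-degree and total in-degree at most $\binom n2$. Theorem~\ref{thm:main} shows that this condition is sufficient for large $n$ whenever the numbers $\binom n2-\sum_c d^+_{T_c}(v)$ form the score sequence of a tournament. We do not know whether it is sufficient in general.

Our value of $n_0$ is very large, as it depends on Theorem~\ref{thm:KO}. The statement fails for $n=3$, and it would be interesting to know whether there are any further exceptions. One may also ask for the largest number of arc-disjoint transversal Hamilton cycles in a collection that is not balanced.

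\end{document}
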